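\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathrm S}
\newcommand{\Dir}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cb}{\bar c}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\title[Rigidity of concave spherical balls]{Rigidity of concave spherical balls without boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

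\begin{document}

\begin{abstract}
We prove Gromov's conjecture that geodesic balls of radius at least $\pi/2$ in the round sphere are length extremal for scalar curvature.
Neither completeness nor a mean curvature bound is assumed.
The closed balls are even length rigid, and on the open hemisphere the only equality cases are spherical lunes.
The proof uses the boundary value problem and the almost rigidity argument of Cecchini--Hirsch--Zeidler, twisted by the hyperbolic metric of the ball.
As applications, we show that every closed simply connected manifold of dimension at least five carries a length rigid metric, and we treat spheres with finitely many punctures.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Llarull~\cite{Llarull}, one cannot enlarge the round metric $g_0$ of the unit sphere $\Sph^n$ without lowering the scalar curvature somewhere.
Many other closed manifolds are now known to share this property~\cite{GS,LZ,FSS,Sym}.

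For a domain in such a manifold, comparison theorems usually need a hypothesis at the edge of the domain.
The standard one is a lower bound for the mean curvature of the boundary, as in the work of Lott~\cite{Lott}, Brendle~\cite{Brendle}, Cecchini--Hirsch--Zeidler~\cite{CHZ} and Wang--Wang--Xie--Zhu~\cite{WWXZ}.
Gromov predicted that no such hypothesis is needed for sufficiently large domains in the sphere.
This article confirms his prediction for balls, with the optimal radius.

We use the following terminology, which goes back to Gromov~\cite[Section~4]{GromovDozen}.

\begin{definition}
Let $(N,g_N)$ be a Riemannian manifold, possibly incomplete or with boundary.
A \emph{competitor} is a smooth metric $g$ on $N$ with $g\geq g_N$ and $\scal_g\geq\scal_{g_N}$.
The manifold is \emph{length extremal} if every competitor satisfies $\scal_g=\scal_{g_N}$.
It is \emph{length rigid} if $g_N$ is the only competitor.
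\end{definition}

Let $B_R\subset\Sph^n$ be an open geodesic ball of radius $R$.
For $R<\pi/2$ it is not length extremal.
Indeed, if $t$ is the sine of the distance to the center, then $g_0=(1-t^2)^{-1}dt^2+t^2g_{\Sph^{n-1}}$, and replacing $1-t^2$ by $1-\kappa t^2$ with $1<\kappa<\sin^{-2}R$ gives a larger metric of constant curvature $\kappa$.
Gromov's conjecture on the \emph{extremality of concave spherical balls}~\cite[Section~11.12]{GromovMetric} asserts that for $R\geq\pi/2$ no metric $g\geq g_0$ on the ball has $\scal_g>n(n-1)$.
Our main result proves the conjecture in all dimensions, in a stronger form.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $\pi/2\leq R\leq\pi$.
Let $(M,g)$ be a connected $n$-dimensional Riemannian spin manifold without boundary, not necessarily complete, with $\scal_g\geq n(n-1)$.
Let $f\colon M\to B_R$ be a smooth proper $1$-Lipschitz map of non-zero degree.
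Then $\scal_g=n(n-1)$ everywhere.
If $R>\pi/2$, then $f$ is an isometry.

In particular, $B_R$ is length extremal for $R\geq\pi/2$ and length rigid for $R>\pi/2$.
\end{theorem}

The last statement is the case $f=\id$, in which the spin condition holds automatically.

To our knowledge, the conjecture was open for every $R<\pi$.
The case $R=\pi$ is the once-punctured sphere.
It follows from the rigidity of the sphere with two antipodal punctures, which was studied by Gromov~\cite{GromovFour} and established by Hu--Liu--Shi~\cite{HLS} and Hirsch--Kazaras--Khuri--Zhang~\cite{HKKZ} for $n=3$, and by B\"ar--Brendle--Hanke--Wang~\cite{BBHW} and Wang--Xie~\cite{WX} for $n\geq3$.
For the hemisphere, Gromov~\cite{GromovMetric} obtained a non-sharp lower bound for the Lipschitz constant of $f$, and Xie~\cite{Xie} found a bound which is smaller than $1$ but tends to $1$ as $n\to\infty$.
Theorem~\ref{thm:main} gives the sharp constant in each dimension.

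\begin{corollary}\label{cor:lipschitz}
Let $(M,g)$ be as in Theorem~\ref{thm:main}.
Then every proper Lipschitz map $M\to B_{\pi/2}$ of non-zero degree, smooth or not, has Lipschitz constant at least $1$.
\end{corollary}

At the critical radius the open ball fails to be rigid, and our second result lists all of its competitors.
Write $B_{\pi/2}=\Sph^n\cap\{x_0>0\}$ in coordinates $x_0,\dots,x_n$ on $\R^{n+1}$.
Define $\varrho>0$ and $\alpha\in(0,\pi)$ by $x_1=\varrho\cos\alpha$ and $x_0=\varrho\sin\alpha$.

\begin{theorem}\label{thm:lunes}
Let $n\geq2$.
Up to an isometry of $(B_{\pi/2},g_0)$, the competitors on the open hemisphere are exactly the metrics
\begin{equation}\label{eq:lune}
 g_0+\lambda(\alpha)\,\varrho^2d\alpha^2,\qquad \lambda\colon(0,\pi)\to[0,\infty)\text{ smooth}.
\end{equation}
Only $g_0$ among them extends continuously to the equator.
Hence the closed hemisphere is length rigid.
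\end{theorem}

The metric \eqref{eq:lune} is a spherical lune with opening angle $\int_0^\pi\sqrt{1+\lambda}\,d\alpha\in[\pi,\infty]$.
Theorem~\ref{thm:lunes} may be contrasted with the counterexamples of Brendle--Marques--Neves~\cite{BMN} to Min-Oo's conjecture, in which the boundary data are prescribed but $g\geq g_0$ is not required.

Our method comes from the work of Cecchini--Hirsch--Zeidler~\cite{CHZ} on spin fill-ins, which builds on~\cite{GS,Lott}.
From it we take a local boundary value problem whose index is $\deg(f)$ in both parities of $n$, the estimate of its error terms by trace norms, and the passage from a sequence of almost parallel spinors to a parallel one.
The use of a potential to absorb boundary terms is due to Zeidler~\cite{Zeidler} and Cecchini~\cite{Cecchini}, and it leads to sharp results for warped products in~\cite{CZ,BBHW,WX,CW}.

The new ingredient is to twist by the \emph{complete hyperbolic metric} in the conformal class of $B_R$.
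Its curvature has the wrong sign for the estimate of Goette--Semmelmann, so we do not estimate it separately.
Together with the derivative of a suitable potential, it factors into products of commuting non-negative operators, see Lemma~\ref{lem:factorization}.
The coefficients of these products are non-negative exactly when $R\geq\pi/2$.
The potential can then be made to blow up inside the ball at an arbitrarily small cost, which removes the mean curvature from the problem.

We give two applications.
Gromov~\cite[Section~4, Problem~C]{GromovDozen} asked which manifolds carry extremal or rigid metrics, and in particular whether every closed manifold admitting non-negative scalar curvature has a length extremal metric.
By Theorem~\ref{thm:main}, a concave ball stays rigid inside any ambient manifold.
Combined with a unique continuation argument, this answers the question for simply connected manifolds of dimension at least five.

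\begin{theorem}\label{thm:closed}
Every closed simply connected manifold of dimension $n\geq5$ carries a length rigid metric.
\end{theorem}

The manifold need not be spin, and it need not admit non-negative scalar curvature.
Accordingly, the scalar curvature of our metrics may change sign.

Gromov~\cite[Section~11.12]{GromovMetric} also conjectured that spheres with finitely many punctures are length extremal.
Besides the antipodal case mentioned above, this is known for competitors which are bounded from above, by Chu--Lee--Zhu~\cite{CLZ}.
For general competitors the answer depends on the position of the punctures.

\begin{theorem}\label{thm:punctures}
Let $n\geq3$.
\begin{enumerate}
\item If $P\subset\Sph^n$ is a finite subset of an open hemisphere, then $\Sph^n\setminus P$ is length rigid.
\item For every $\sigma>0$ there are a finite set $P\subset\Sph^n$ and a metric $g\geq g_0$ on $\Sph^n\setminus P$ with $\scal_g\geq\sigma$.
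\end{enumerate}
\end{theorem}

The second part is elementary and may be known to experts.

Section~\ref{sec:notation} sets up the boundary value problem and states what we use from~\cite{CHZ}.
Section~\ref{sec:formula} contains the factorization and the resulting integral inequality.
Theorem~\ref{thm:main} and Corollary~\ref{cor:lipschitz} are proved in Section~\ref{sec:almost}, and Theorem~\ref{thm:lunes} in Section~\ref{sec:hemisphere}.
The applications follow in Section~\ref{sec:applications}, with the unique continuation lemma deferred to Appendix~\ref{app:continuation}.

\section{Notation and conventions}\label{sec:notation}

Until the end of Section~\ref{sec:hemisphere}, let $R$, $(M,g)$ and $f$ be as in Theorem~\ref{thm:main}.
We write $r$ for the distance to the center of $B_R$ and $\nabla^0$ for the Levi-Civita connection of $g_0$.
Vectors on $B_R$ are measured with $g_0$.
Functions and vector fields on $B_R$ are pulled back by $f$ without change of notation.
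On spinors, $\langle\cdot,\cdot\rangle$ is the real part of the Hermitian product.
The boundary of the Euclidean unit ball has mean curvature $n-1$.

\subsection{The hyperbolic connection}\label{subsec:connection}
On $B_R$ we define
\[
 u=\cos r-\cos R>0,\qquad V=-\frac{\nabla^0u}{u}=\frac{\sin r}{u}\,\partial_r,\qquad
 p=\frac{\sin^2R}{u^2},\qquad q=-\frac{\cos R}{u}.
\]
Then $p\geq0$, and $q\geq0$ because $R\geq\pi/2$.
Moreover, $q>0$ if $R>\pi/2$.

Let $\tilde g=u^{-2}g_0$.
We identify $(TB_R,g_0)$ with $(TB_R,\tilde g)$ by the bundle isometry $Z\mapsto uZ$.
The Levi-Civita connection of $\tilde g$ then becomes the $g_0$-metric connection
\begin{equation}\label{eq:connection}
 \tilde\nabla_XZ=\nabla^0_XZ+\langle V,Z\rangle X-\langle X,Z\rangle V.
\end{equation}

\begin{lemma}\label{lem:model}
The connection $\tilde\nabla$ and its curvature $\tilde R$ satisfy
\begin{gather*}
 \tilde R(X,Y)Z=-p\bigl(\langle Y,Z\rangle X-\langle X,Z\rangle Y\bigr),\\
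 \tilde\nabla_XV=(p+q)X,\qquad |V|^2=p+2q-1.
\end{gather*}
Away from the center, $\tilde\nabla_{\partial_r}\partial_r=0$ and $\tilde\nabla_X\partial_r=kX$ for $X\perp\partial_r$, where $k=\cot r+|V|>0$.
\end{lemma}

\begin{proof}
We have $\Hess u=-\cos r\,g_0$ and $|du|=\sin r$.
By the formula for a conformal change, all sectional curvatures of $\tilde g$ are equal to
\[
 u^2-2u\cos r-\sin^2r=(u-\cos r)^2-1=-\sin^2R.
\]
This gives $\tilde R$.
Dividing $\sin^2r=1-(u+\cos R)^2$ by $u^2$ gives $|V|^2$.
Next, $\nabla^0_XV=(1-q)X+\langle V,X\rangle V$, so \eqref{eq:connection} yields $\tilde\nabla_XV=(1-q+|V|^2)X=(p+q)X$.
The formulas for $\partial_r$ are immediate from \eqref{eq:connection}, and $k=(1-\cos R\cos r)/(u\sin r)$ is positive.
\end{proof}

Thus $\tilde g$ is the complete metric of constant curvature $-\sin^2R$ on $B_R$.
For $R=\pi$ it is the Euclidean metric given by stereographic projection.

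\subsection{The spinor bundle}\label{subsec:bundle}
As in~\cite[Section~2.3]{CHZ}, let $S=S^+\oplus S^-$ be the spinor bundle of $TM\oplus f^\ast TB_R$ with the metric $g\oplus(-g_0)$.
It exists because $M$ is spin and $B_R$ is contractible.
Its fiber is $\bigwedge\R^n\otimes\mathbb C$, graded by parity.
There are odd Clifford actions $c$ of $TM$ and $\cb$ of $f^\ast TB_R$ with
\[
 c(\xi)^2=-|\xi|^2,\qquad \cb(\eta)^2=|\eta|^2,\qquad c(\xi)\cb(\eta)=-\cb(\eta)c(\xi),
\]
where $c(\xi)$ is skew-adjoint and $\cb(\eta)$ is self-adjoint.
We give $S$ the connection $\nabla$ induced by the Levi-Civita connection of $g$ and by $f^\ast\tilde\nabla$, and we put $\Dir=\sum_ic(e_i)\nabla_{e_i}$.

At a point $x\in M$, choose orthonormal bases $(e_i)$ of $T_xM$ and $(\bar e_i)$ of $T_{f(x)}B_R$ such that $df(e_i)=\mu_i\bar e_i$ with $0\leq\mu_i\leq1$.
The endomorphisms
\[
 \epsilon_i=\cb(\bar e_i)c(e_i),\qquad i=1,\dots,n,
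\]
are commuting self-adjoint involutions of $S_x$.
If $A$ is an endomorphism of $T_{f(x)}B_R$, then the same construction with a singular value decomposition of $A\circ df$ shows that
\begin{equation}\label{eq:trace}
 \Bigl|\sum_i\bigl\langle c(e_i)\cb(A\,df(e_i))\Psi,\Psi\bigr\rangle\Bigr|
 \leq|A\circ df|_{\tr}\,|\Psi|^2\leq|A|_{\tr}\,|\Psi|^2.
\end{equation}
Here $|\cdot|_{\tr}$ is the sum of the singular values.

The Lichnerowicz formula reads $\Dir^2=\nabla^\ast\nabla+\frac14\scal_g+\mathcal R$.
For $X\perp Y$, the skew map $Z\mapsto\langle Y,Z\rangle X-\langle X,Z\rangle Y$ acts on $S$ by $\frac12\cb(X)\cb(Y)$.
Hence Lemma~\ref{lem:model} gives
\begin{equation}\label{eq:twisting}
 \mathcal R=-\frac p2\sum_{i<j}\mu_i\mu_j\,c(e_i)c(e_j)\cb(\bar e_i)\cb(\bar e_j)
 =\frac p2\sum_{i<j}\mu_i\mu_j\,\epsilon_i\epsilon_j.
\end{equation}

For a vector field $\eta$ on the ball, we set
\[
 \nabla^\eta_\xi=\nabla_\xi-\tfrac12c(\xi)\cb(\eta),\qquad
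 \Dir_\eta=\sum_ic(e_i)\nabla^\eta_{e_i}=\Dir+\tfrac n2\,\cb(\eta).
\]

\subsection{The local boundary condition}\label{subsec:boundary}
Let $s\in(0,R)$ be a regular value of $r\circ f$.
Since $f$ is proper, $M_s=f^{-1}(\overline B_s)$ is a compact manifold with boundary.
Let $\nu$ be its interior unit normal and $H_s$ its mean curvature.
We impose
\begin{equation}\label{eq:bc}
 c(\nu)\Psi=-\cb(\partial_r)\Psi\quad\text{on }\partial M_s.
\end{equation}
This is the self-adjoint elliptic boundary condition of~\cite[Section~2.3]{CHZ} for the map $M_s\to(\overline B_s,\tilde g)$.
It preserves the grading.
We use two results about it.

The first is the integrated Lichnerowicz formula together with the boundary estimate~\cite[(2.2) and Lemma~4.2]{CHZ}.
It says that smooth sections satisfying \eqref{eq:bc} obey
\begin{equation}\label{eq:CHZ}
\begin{split}
 \int_{M_s}|\Dir\Psi|^2\geq{}&\int_{M_s}\Bigl(|\nabla\Psi|^2+\tfrac14\scal_g|\Psi|^2+\langle\mathcal R\Psi,\Psi\rangle\Bigr)\\
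 &+\frac12\int_{\partial M_s}\bigl(H_s-|W|_{\tr}\bigr)|\Psi|^2,
\end{split}
\end{equation}
where $W$ is the Weingarten map of the target boundary composed with $df|_{T\partial M_s}$.
In our case $W\xi=\tilde\nabla_{df(\xi)}\partial_r=k\,df(\xi)$, so $|W|_{\tr}\leq(n-1)k$.

The second is the index formula~\cite[Theorem~A.3]{CHZ}.
It says that, if the target is a convex Euclidean domain, then the part of the Dirac operator acting on $S^+$ has index $\deg(f)$ under this boundary condition, for even and odd $n$ alike.

\begin{lemma}\label{lem:existence}
For every smooth vector field $\eta$ on $\overline B_s$, there is a non-zero smooth solution of $\Dir_\eta\Psi=0$ on $M_s$ which satisfies \eqref{eq:bc}.
It can be chosen in $S^+$ if $\deg(f)>0$.
\end{lemma}

\begin{proof}
The manifold $(\overline B_s,(1+\cos r)^{-2}g_0)$ is a Euclidean ball.
Identify its tangent bundle with $(T\overline B_s,g_0)$ as in Section~\ref{subsec:connection}.
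Then it gives rise to the same bundle $S$, the same Clifford actions and the same boundary condition.
Its Dirac operator differs from $\Dir_\eta$ by an odd term of order zero.
Thus $\Dir_\eta$ also has index $\deg(f)\neq0$.
Elements of its kernel are smooth by elliptic regularity.
\end{proof}

\begin{example}\label{ex:identity}
Let $M=B_R$ and $f=\id$.
Write $g=g_0(U\cdot,U\cdot)$, where $U\geq\id$ is $g_0$-symmetric.
Then $S=\bigwedge TB_R\otimes\mathbb C$ with
\[
 c(\xi)=U\xi\wedge{}-\iota_{U\xi},\qquad \cb(\eta)=\eta\wedge{}+\iota_\eta,
\]
and $S^+$ consists of the elements of even degree, compare~\cite[Example~2.1]{CHZ}.
We may take for $\bar e_i$ the eigenvectors of $U$, with eigenvalues $1/\mu_i$, and $e_i=\mu_i\bar e_i$.
The involution $\epsilon_i$ acts on a monomial $\bar e_I$ by $-1$ if $i\in I$ and by $+1$ otherwise.
\end{example}

\section{The factorized integral formula}\label{sec:formula}

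The potential $V$ and the twisting curvature will enter through the smooth self-adjoint endomorphism
\begin{equation}\label{eq:Q}
 \Q=\mathcal R+\frac{n-1}2\sum_ic(e_i)\cb\bigl(\tilde\nabla_{df(e_i)}V\bigr)+\frac{n(n-1)}4\bigl(|V|^2+1\bigr).
\end{equation}
The following identity is the reason for our choice of $u$.

\begin{lemma}\label{lem:factorization}
At every point of $M$,
\[
 \Q=\frac p2\sum_{i<j}(1-\mu_i\epsilon_i)(1-\mu_j\epsilon_j)+\frac{(n-1)q}2\sum_i(1-\mu_i\epsilon_i).
\]
Consequently, $\Q\geq\frac{(n-1)q}{2}\sum_i(1-\mu_i)\geq0$.
\end{lemma}

\begin{proof}
Put $t_i=\mu_i\epsilon_i$ and note that $c(e_i)\cb(df(e_i))=-t_i$.
By \eqref{eq:twisting} and Lemma~\ref{lem:model},
\[
 \Q=\frac p2\sum_{i<j}t_it_j-\frac{n-1}2(p+q)\sum_it_i+\frac{n(n-1)}4(p+2q).
\]
This is the claimed expression, because
\[
 \sum_{i<j}(1-t_i)(1-t_j)=\frac{n(n-1)}2-(n-1)\sum_it_i+\sum_{i<j}t_it_j.
\]
The self-adjoint operators $1-t_i$ commute and satisfy $1-t_i\geq1-\mu_i\geq0$.
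So their products are non-negative.
\end{proof}

\begin{remark}
For $g=g_0$ and $f=\id$, the function $\sqrt u$ is a $\nabla^V$-parallel section of the bundle in Example~\ref{ex:identity}.
It lies in the eigenspace of the \emph{largest} eigenvalue of $\mathcal R$.
For $R<\pi$, bounding $\mathcal R$ from below by a scalar would therefore lose a multiple of $p$, which blows up at $\partial B_R$.
\end{remark}

We now add a radial correction to $V$.
Its cost is expressed through the functions
\[
 w=u\sin^{n-1}r,\qquad m=-\frac{w'}{w}=|V|-(n-1)\cot r,
\]
where a prime denotes the derivative in $r$.

\begin{proposition}\label{prop:integral}
Let $s\in(0,R)$ be a regular value of $r\circ f$.
Let $b\colon[0,s]\to[0,\infty)$ be smooth and zero near $0$, and set $\eta=V+b(r)\partial_r$.
Then every smooth section $\Psi$ on $M_s$ satisfying \eqref{eq:bc} obeys
\begin{align*}
 \int_{M_s}|\Dir_\eta\Psi|^2\geq{}&\int_{M_s}\Bigl(|\nabla^\eta\Psi|^2+\tfrac14\bigl(\scal_g-n(n-1)\bigr)|\Psi|^2+\langle\Q\Psi,\Psi\rangle\Bigr)\\
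 &+\frac{n-1}2\int_{M_s}\Bigl(\frac n2b^2+mb-|b'|\Bigr)|\Psi|^2\\
 &+\frac12\int_{\partial M_s}\bigl(H_s+(n-1)(b(s)-\cot s)\bigr)|\Psi|^2.
\end{align*}
\end{proposition}

\begin{proof}
Expanding the squares gives
\begin{align*}
 |\Dir_\eta\Psi|^2&=|\Dir\Psi|^2+n\langle\Dir\Psi,\cb(\eta)\Psi\rangle+\tfrac{n^2}4|\eta|^2|\Psi|^2,\\
 |\nabla^\eta\Psi|^2&=|\nabla\Psi|^2+\langle\Dir\Psi,\cb(\eta)\Psi\rangle+\tfrac n4|\eta|^2|\Psi|^2.
\end{align*}
Let $E_\eta=\Dir\cb(\eta)+\cb(\eta)\Dir=\sum_ic(e_i)\cb(\tilde\nabla_{df(e_i)}\eta)$.
By Green's formula and \eqref{eq:bc},
\begin{align*}
 2\int_{M_s}\langle\Dir\Psi,\cb(\eta)\Psi\rangle
 &=\int_{M_s}\langle E_\eta\Psi,\Psi\rangle-\int_{\partial M_s}\langle c(\nu)\Psi,\cb(\eta)\Psi\rangle\\
 &=\int_{M_s}\langle E_\eta\Psi,\Psi\rangle+\int_{\partial M_s}(|V|+b)|\Psi|^2.
\end{align*}
Combining these identities with \eqref{eq:CHZ}, we find
\begin{align*}
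 \int_{M_s}\bigl(|\Dir_\eta\Psi|^2-|\nabla^\eta\Psi|^2\bigr)
 \geq{}&\int_{M_s}\Bigl\langle\Bigl(\frac{\scal_g}4+\mathcal R+\frac{n-1}2E_\eta+\frac{n(n-1)}4|\eta|^2\Bigr)\Psi,\Psi\Bigr\rangle\\
 &+\frac12\int_{\partial M_s}\bigl(H_s+(n-1)(|V|+b-k)\bigr)|\Psi|^2.
\end{align*}
The boundary term is the stated one, since $k-|V|=\cot r$.

By \eqref{eq:Q}, the endomorphism in the interior integral equals
\[
 \frac{\scal_g-n(n-1)}4+\Q+\frac{n-1}2\Bigl(E_{b\partial_r}+n|V|b+\frac n2b^2\Bigr).
\]
By Lemma~\ref{lem:model}, the symmetric endomorphism $\tilde\nabla(b\partial_r)$ has the eigenvalue $b'$ in the radial direction and $kb\geq0$ in the other $n-1$ directions.
So \eqref{eq:trace} gives $E_{b\partial_r}\geq-|b'|-(n-1)kb$.
It remains to note that $n|V|-(n-1)k=m$.
\end{proof}

\section{Almost rigidity along an exhaustion}\label{sec:almost}

We have no control over $H_s$, so the correction $b$ must be large on $\partial M_s$.
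The function $w$ is smooth on $[0,R]$ and vanishes at $R$.
Hence
\begin{equation}\label{eq:divergence}
 \int_t^R\frac{dr}{w(r)}=\infty\qquad\text{for }0<t<R.
\end{equation}
This divergence, which is only logarithmic for $R<\pi$, allows us to choose $b$ large on the boundary with an interior error that tends to zero.
We then pass to a limit in the manner of~\cite[Section~5]{CHZ}.

\begin{proposition}\label{prop:parallel}
We have $\scal_g=n(n-1)$, and there is a nowhere vanishing smooth section $\Psi$ of $S\to M$ with
\[
 \nabla^V\Psi=0,\qquad \Q\Psi=0.
\]
If $\deg(f)>0$, then $\Psi$ can be chosen in $S^+$.
\end{proposition}

\begin{proof}
Since $m\to\infty$ as $r\to R$, we can fix $r_1\in(0,R)$ with $m>0$ on $[r_1,R)$.
Fix a smooth function $\zeta\colon[0,R)\to[0,1]$ which is $0$ near $0$ and $1$ on $[r_1,R)$.
Let $K=f^{-1}(\overline B_{r_1})$.
A proper map of non-zero degree is surjective.
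Hence $M$ is non-compact, and the compact set $K$ has non-empty interior.

By Sard's theorem, $r\circ f$ has regular values $\rho_j>r_1$ with $\rho_j\to R$.
For $0<r<\rho_j$ define
\[
 \beta_j(r)=\frac2n\Bigl(w(r)\int_r^{\rho_j}\frac{dt}{w(t)}\Bigr)^{-1},\qquad b_j=\zeta\beta_j.
\]
Logarithmic differentiation gives $\beta_j'=m\beta_j+\frac n2\beta_j^2$.
On $[r_1,\rho_j)$ the right-hand side is positive, and therefore
\[
 \tfrac n2b_j^2+mb_j-|b_j'|=0\quad\text{on }[r_1,\rho_j).
\]
By \eqref{eq:divergence} and the differential equation, $b_j\to0$ in $C^1$ on compact subsets of $[0,R)$.
In particular,
\[
 \delta_j=\frac{n-1}2\sup_{(0,r_1]}\Bigl|\frac n2b_j^2+mb_j-|b_j'|\Bigr|\longrightarrow0.
\]

Fix $j$.
As $r\circ f\colon M\to[0,R)$ is proper, all $s$ near $\rho_j$ are regular values, and $H_s$ is bounded uniformly for these $s$.
On the other hand, $b_j(s)\to\infty$ as $s\nearrow\rho_j$.
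So there is a regular value $s_j$ with $\max\{r_1,\rho_j-1/j\}<s_j<\rho_j$ such that
\[
 H_{s_j}+(n-1)\bigl(b_j(s_j)-\cot s_j\bigr)\geq2.
\]

Let $\eta_j=V+b_j\partial_r$, and let $\Psi_j\neq0$ be the solution on $M_{s_j}$ provided by Lemma~\ref{lem:existence}.
Proposition~\ref{prop:integral} yields
\begin{equation}\label{eq:almost}
\begin{split}
 \int_{M_{s_j}}\Bigl(|\nabla^{\eta_j}\Psi_j|^2+\tfrac14\bigl(\scal_g-n(n-1)\bigr)|\Psi_j|^2+\langle\Q\Psi_j,\Psi_j\rangle\Bigr)\qquad&\\
 +\int_{\partial M_{s_j}}|\Psi_j|^2\leq\delta_j\int_K|\Psi_j|^2.&
\end{split}
\end{equation}
All terms on the left are non-negative by Lemma~\ref{lem:factorization}.
If $\Psi_j$ vanished on $K$, it would be $\nabla^{\eta_j}$-parallel and zero on $\partial M_{s_j}$.
Every component of $M_{s_j}$ has non-empty boundary, because $M$ is connected and non-compact, so this would force $\Psi_j=0$.
We may therefore normalize $\int_K|\Psi_j|^2=1$.

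Let $L\supset K$ be a compact connected domain in $M$ with smooth boundary.
There is a constant $C_L$ such that all $\Phi\in W^{1,2}(L,S)$ satisfy
\begin{equation}\label{eq:poincare}
 \|\Phi\|_{W^{1,2}(L)}\leq C_L\bigl(\|\nabla^V\Phi\|_{L^2(L)}+\|\Phi\|_{L^2(K)}\bigr).
\end{equation}
Otherwise Rellich's theorem would produce a non-zero $\nabla^V$-parallel section on $L$ which vanishes on $K$, and this is impossible on a connected domain.

For large $j$ we have $L\subset M_{s_j}$, and \eqref{eq:almost} gives
\[
 \|\nabla^V\Psi_j\|_{L^2(L)}\leq\sqrt{\delta_j}+\tfrac12\bigl(\sup\nolimits_Lb_j\bigr)\|\Psi_j\|_{L^2(L)}.
\]
Since $\sup_Lb_j\to0$, the last term can be absorbed in \eqref{eq:poincare}.
Thus $(\Psi_j)$ is bounded in $W^{1,2}(L)$, and $\nabla^V\Psi_j\to0$ in $L^2(L)$.

Domains such as $L$ exhaust $M$.
So a subsequence converges in $L^2_{\mathrm{loc}}$ to a section $\Psi$ with $\nabla^V\Psi=0$ and $\int_K|\Psi|^2=1$.
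Being parallel and non-zero, $\Psi$ is smooth and vanishes nowhere.
It lies in $S^+$ if all $\Psi_j$ do.
Passing to the limit in \eqref{eq:almost} on each $L$, we obtain $\scal_g=n(n-1)$ and $\langle\Q\Psi,\Psi\rangle=0$.
As $\Q\geq0$, the latter means $\Q\Psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:parallel} shows that $\scal_g=n(n-1)$.
Suppose that $R>\pi/2$, so that $q>0$.
Since $\Q$ has a kernel at every point, Lemma~\ref{lem:factorization} forces $\mu_1=\dots=\mu_n=1$ everywhere.
Thus $f$ is a proper local isometry, and hence a Riemannian covering.
As $M$ is connected and $B_R$ is simply connected, $f$ is an isometry.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lipschitz}]
Suppose that the Lipschitz constant is smaller than some $\ell<1$.
Regard the map as $\R^{n+1}$-valued, mollify it in the charts of a locally finite atlas, patch by a partition of unity, and project back to the sphere, compare~\cite{GW}.
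This gives smooth $\ell$-Lipschitz approximations in the fine $C^0$-topology.
A sufficiently close one maps into $B_{\pi/2}$ and is properly homotopic to the given map.
It is $1$-Lipschitz for the metric $\ell^2g$, whose scalar curvature exceeds $n(n-1)$.
This contradicts Theorem~\ref{thm:main}.
\end{proof}

\section{The equality case on the hemisphere}\label{sec:hemisphere}

For $R=\pi/2$ we have $u=x_0$, $p=u^{-2}$ and $q=0$.
The equation $\Q\Psi=0$ now leaves one singular value free.
We control it by differentiating the spinor.

\begin{lemma}\label{lem:codazzi}
Let $g=g_0(U\cdot,U\cdot)$ be a competitor on $B_{\pi/2}$, with $U$ as in Example~\ref{ex:identity}, and let $T=U-\id$.
Then $T$ has rank at most one everywhere, and $C=T/u$ satisfies the Codazzi equation $(\nabla^0_XC)Y=(\nabla^0_YC)X$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the section of $S^+$ given by Proposition~\ref{prop:parallel} for $f=\id$.
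By Lemma~\ref{lem:factorization} and Example~\ref{ex:identity}, the monomials $\bar e_I$ are eigenvectors of $\Q$, and the eigenvalue is at least $p/2$ if $|I|\geq2$.
Since $\Psi$ is even and $\Q\Psi=0$, it has degree zero.
In other words, $\Psi$ is a nowhere vanishing function.
The equation $\Q\Psi=0$ then says that $(1-\mu_i)(1-\mu_j)=0$ for $i\neq j$, which is the claim about the rank.

For every vector field $Y$ we have $c(Y)\Psi=\cb(UY)\Psi=\Psi\,UY$.
Differentiating the first equality in the direction $X$ gives
\[
 \Psi\,\bigl(U\nabla^g_XY-\tilde\nabla_X(UY)\bigr)=\bigl(\cb(UY)-c(Y)\bigr)\nabla_X\Psi=2\iota_{UY}\nabla_X\Psi,
\]
where $\nabla^g$ is the Levi-Civita connection of $g$.
Since $\nabla^V\Psi=0$,
\[
 2\nabla_X\Psi=c(X)\cb(V)\Psi=\Psi\,\bigl(UX\wedge V-\langle UX,V\rangle\bigr).
\]
We insert this, divide by $\Psi$ and use \eqref{eq:connection} to get
\[
 U\nabla^g_XY=\nabla^0_X(UY)-\langle V,UY\rangle TX+\langle TX,UY\rangle V.
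\]
The expression $\langle TX,UY\rangle$ is symmetric in $X$ and $Y$.
So is $\langle V,TY\rangle TX$, because $T$ is symmetric of rank at most one.
As $\nabla^g$ and $\nabla^0$ are torsion-free, antisymmetrization yields
\[
 (\nabla^0_XT)Y+\langle V,X\rangle TY=(\nabla^0_YT)X+\langle V,Y\rangle TX.
\]
This is the Codazzi equation for $C$, since $u\nabla^0_XC=\nabla^0_XT+\langle V,X\rangle T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lunes}]
Let $g$ be a competitor.
We regard the tensor $C$ of Lemma~\ref{lem:codazzi} as an $\R^{n+1}$-valued $1$-form on the hemisphere.
It is closed, because $C$ is symmetric and satisfies the Codazzi equation.
So $C=dG$ for a smooth map $G\colon B_{\pi/2}\to\R^{n+1}$.
On the half-space $\{x_0>0\}$ define the $1$-homogeneous function $\Phi(x)=\langle x,G(x/|x|)\rangle$.
Since $\langle x,dG\rangle=0$, its gradient is $G(x/|x|)$.
Hence the Euclidean Hessian of $\Phi$ has rank at most one, and it restricts to $C$ on the hemisphere.

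By the Gauss equation, the graph of $\Phi|_{\{x_0=1\}}$ is a complete flat hypersurface in $\R^{n+1}$.
The cylinder theorem of Hartman--Nirenberg~\cite{HN} states that such a hypersurface is invariant under an $(n-1)$-dimensional space of translations.
As our hypersurface is a graph, these translations project injectively to $\R^n$.
After a rotation of $x_1,\dots,x_n$, the restriction $\Phi|_{\{x_0=1\}}$ is thus a function of $x_1$ plus a linear function.
By homogeneity, $\Phi=\varrho\,\varphi(\alpha)$ up to a linear function, with $\varphi$ smooth on $(0,\pi)$.
Its Hessian is $(\varphi''+\varphi)\varrho\,d\alpha^2$.
Since $u=\varrho\sin\alpha$, we obtain
\[
 T=\kappa(\alpha)\,\varrho^2d\alpha^2,\qquad \kappa=(\varphi''+\varphi)\sin\alpha,
\]
and $\kappa\geq0$ because $T\geq0$.
The covector $\varrho\,d\alpha$ has unit length.
So $g$ has the form \eqref{eq:lune} with $\lambda=(1+\kappa)^2-1$.

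Conversely, the change of variable $d\hat\alpha=\sqrt{1+\lambda}\,d\alpha$ shows that \eqref{eq:lune} is locally isometric to $g_0$.
Hence it is a competitor.

Finally, approach a point of $\Sph^n\cap\{x_0=x_1=0\}$ with $\alpha$ fixed.
Then $g-g_0$ tends to $\lambda(\alpha)(\cos\alpha\,dx_0-\sin\alpha\,dx_1)^2$.
These limits agree for all $\alpha\in(0,\pi)$ only if $\lambda=0$.
\end{proof}

\section{Applications to closed manifolds and punctured spheres}\label{sec:applications}

Call a symmetric bilinear form $A$ on an $n$-dimensional Riemannian manifold $(N,g_N)$ \emph{$(n-1)$-positive} if $(\tr A)g_N-A$ is positive definite.
Equivalently, any $n-1$ of its eigenvalues have a positive sum.
This condition is convex and conformally invariant, and it is preserved by adding a positive semi-definite form.
Lemma~\ref{lem:continuation} shows that rigidity spreads across a region which carries a function with $(n-1)$-positive Hessian.

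To produce such functions we use handle decompositions without handles of codimension less than two.
Their relation to mean convexity goes back to Lawson--Michelsohn~\cite{LM}.

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $N$ be closed and simply connected of dimension $n\geq5$.
By handle trading~\cite[Theorem~8.1]{Milnor}, it has a Morse function with exactly one critical point of index $0$ and none of index $1$.
Let $\phi$ be its negative.
After an affine change of $\phi$, we may assume that $\{\phi\geq-1\}$ is a coordinate disc $\{|x|\leq1\}$ on which $\phi=-|x|^2$.
All critical points in $X=\{\phi\leq-\frac1{16}\}$ have index at most $n-2$.

Choose a metric $g_1$ which equals $dx^2$ on the disc and for which, at each critical point in $X$, every eigenvalue of $\Hess\phi$ is $-1$ or $n$.
The eigenvalue $n$ occurs at least twice, so $\Hess_{g_1}\phi$ is $(n-1)$-positive near these points.
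Set
\[
 A_\tau=\Hess_{g_1}\phi+\tau|d\phi|_{g_1}^2\,g_1.
\]
By compactness there is a constant $\tau_1>0$ such that $A_{\tau_1}$ is $(n-1)$-positive on $X$.
On the disc, $A_\tau=(4\tau|x|^2-2)g_1$.
For $\tau=\tau_0(\phi)=64/(1-64\phi)$, this is positive definite wherever $|x|\geq\frac14$.

Now choose a smooth function $\omega$ on $(-\infty,0]$ such that
\begin{itemize}
\item $\omega(t)=\log\frac{16}{1-64t}$, and hence $\omega'=\tau_0$, for $t\geq-\frac1{16}$,
\item $\omega'$ is a pointwise convex combination of $\tau_0$ and $\tau_1$ on $[-\frac14,-\frac1{16}]$,
\item $\omega'=\tau_1$ for $t\leq-\frac14$.
\end{itemize}
Then $A_{\omega'(\phi)}$ is $(n-1)$-positive on $X$.
Define $g_N=e^{2\omega(\phi)}g_1$.
For $\Lambda=2\max\omega'$, the form
\[
 \Hess_{g_N}e^{\Lambda\phi}=\Lambda e^{\Lambda\phi}\bigl(A_{\omega'(\phi)}+(\Lambda-2\omega'(\phi))\,d\phi^2\bigr)
\]
is $(n-1)$-positive on $X$ as well.

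In the coordinate $y=8x$, we have $N\setminus X=\{|y|<2\}$, and there $g_N=4(1+|y|^2)^{-2}dy^2$.
This is the ball $B_R$ with $R=2\arctan2>\pi/2$.
By Theorem~\ref{thm:main}, every competitor $g$ agrees with $g_N$ on $N\setminus X$.
Lemma~\ref{lem:continuation}, applied to $e^{\Lambda\phi}$, now gives $g=g_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:punctures}]
Write $d_z$ for the spherical distance to a point $z$.

(1) Choose $o\in\Sph^n$ and $0<t<\pi/2$ such that $P\subset X=\{d_o\leq t\}$.
The complement of $X$ is a ball of radius $\pi-t>\pi/2$.
So every competitor $g$ equals $g_0$ there, by Theorem~\ref{thm:main}.

Let $F$ be a primitive of $\sin^{2-n}$ on $(0,\pi)$.
On $N=\{d_o<\pi/2\}\setminus P$ consider
\[
 \phi=-\cos d_o+\varepsilon\sum_{z\in P}F(d_z).
\]
For the operator $\mathcal L\phi=(\Delta\phi)g_0-\Hess\phi$, we compute
\[
 \mathcal L(-\cos d_o)=(n-1)\cos d_o\;g_0,\qquad
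 \mathcal L\bigl(F(d_z)\bigr)=(n-1)\frac{\cos d_z}{\sin^{n-1}d_z}\,(dd_z)^2.
\]
On $X\setminus P$ the first form is uniformly positive.
The second is bounded from below there, because $d_z\leq2t<\pi$.
Thus $\Hess\phi$ is $(n-1)$-positive on $X\setminus P$ for small $\varepsilon>0$.
Since $n\geq3$, the function $\phi$ tends to $-\infty$ at $P$, so its superlevel sets in $X\setminus P$ are compact.
Lemma~\ref{lem:continuation} gives $g=g_0$.

(2) Below, $c$ and $C$ denote positive constants depending only on $n$.
For small $\delta>0$, let $P$ be a maximal $\delta$-separated subset of $\Sph^n$.
Let $\Omega$ be the set of points at distance greater than $\delta/4$ from $P$.
Put $\gamma(t)=\exp(-16n/(2-t))$ for $t<2$ and $\gamma(t)=0$ for $t\geq2$.
For $\frac14\leq t<2$,
\[
 \gamma''+\frac{n-1}t\gamma'=\frac{16n\,\gamma}{(2-t)^4}\Bigl(16n-2(2-t)-\frac{(n-1)(2-t)^2}t\Bigr)>0.
\]
Consider $\Gamma=\sum_{z\in P}\gamma(d_z/\delta)$ on $\Omega$.
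At each point the number of non-zero summands is bounded, so $0\leq\Gamma\leq C$.
Each summand is subharmonic, because $\gamma'\leq0$ and $\cot d_z\leq1/d_z$.
Every point lies within distance $\delta$ of $P$, so $\Delta\Gamma\geq c\delta^{-2}$.
It follows that
\[
 g_1=(C+1-\Gamma)^{4/(n-2)}g_0
\]
satisfies $g_1\geq g_0$ and $\scal_{g_1}\geq c\delta^{-2}$ on $\Omega$.

Choose a diffeomorphism $\theta\colon(\frac14,\frac12]\to(0,\frac12]$ with $1\leq\theta'\leq3$ which is the identity near $\frac12$.
Then $\theta(t)\leq t$.
Replacing $d_z/\delta$ by $\theta(d_z/\delta)$ in the disjoint balls $\{d_z<\delta/2\}$ defines a diffeomorphism $\Theta\colon\Omega\to\Sph^n\setminus P$ with $\Theta^\ast g_0\leq9g_0$.
Thus $g=9\,\Theta_\ast g_1$ satisfies $g\geq g_0$ and $\scal_g\geq c\delta^{-2}/9$.
The latter exceeds $\sigma$ for small $\delta$.
\end{proof}

\appendix
\section{A unique continuation lemma}\label{app:continuation}

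Goette--Semmelmann~\cite{GS} derived the local extremality of metrics with positive Ricci curvature from the linearized scalar curvature.
We use a weighted version of this idea.
The competitor need not be close to the background metric, because the sign of $g-g_N$ controls the non-linear terms.

\begin{lemma}\label{lem:continuation}
Let $(N,g_N)$ be an $n$-dimensional Riemannian manifold without boundary, let $g$ be a competitor, and let $Z$ be the support of $g-g_N$.
Suppose that $\phi\in C^\infty(N)$ has $(n-1)$-positive Hessian at every point of $Z$, and that $Z\cap\{\phi\geq t\}$ is compact for all $t\in\R$.
Then $g=g_N$.
\end{lemma}

\begin{proof}
All derivatives, traces and norms refer to $g_N$.
Assume that $Z\neq\emptyset$.
After adding a constant we have $\max_Z\phi=0$.
Let $Z_1=Z\cap\{\phi\geq-1\}$ and $h=g-g_N\geq0$.
The constants below may depend on $g$ and $\phi$.

The scalar curvature of $g$ is a sum of three parts: a term of order zero in $h$, a term linear in $\nabla^2h$, and a term quadratic in $\nabla h$.
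Their coefficients depend smoothly on $g^{-1}$.
As $\nabla^2h$ is bounded on the compact set $Z_1$, we obtain
\[
 \bigl|\scal_g-\scal_{g_N}-(\dv\dv h-\Delta\tr h)\bigr|\leq C\bigl(|h|+|\nabla h|^2\bigr)\quad\text{on }Z_1.
\]
By Taylor's formula, a smooth function $F\geq0$ satisfies Glaeser's inequality $|dF|^2\leq CF$ on compact subsets of its domain.
We apply this in finitely many charts to $F=h(Y,Y)$, with $Y=\partial_i$ and $Y=\partial_i+\partial_j$.
This gives $|\nabla h|^2\leq C|h|$ on $Z_1$.
Since $|h|\leq\tr h$ and $\scal_g\geq\scal_{g_N}$, there is a constant $C_1>0$ with
\begin{equation}\label{eq:linear}
 0\leq\dv\dv h-\Delta\tr h+C_1\tr h\quad\text{on }\{\phi\geq-1\}.
\end{equation}
Here we used that all terms vanish outside $Z$.

Choose $c>0$ such that $(\Delta\phi)g_N-\Hess\phi\geq c\,g_N$ on $Z_1$, and let $0<\delta<\min\{1,c/C_1\}$.
Put $a=\max\{\phi+\delta,0\}$, so that $a\leq\delta$ on $Z$.
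The function $v=a^3$ is of class $C^2$, and on $Z_1$ it satisfies
\[
 (\Delta v)g_N-\Hess v=3a^2\bigl((\Delta\phi)g_N-\Hess\phi\bigr)+6a\bigl(|d\phi|^2g_N-d\phi^2\bigr)\geq3c\,a^2g_N.
\]
The supports of $v$ and $h$ meet inside the compact set $Z_1$.
So we may multiply \eqref{eq:linear} by $v$ and integrate by parts twice, which gives
\[
 0\leq\int_N\bigl\langle\Hess v-(\Delta v)g_N+C_1v\,g_N,\,h\bigr\rangle\leq-2c\int_Na^2\tr h.
\]
Hence $h=0$ on the open set $\{\phi>-\delta\}$.
This set meets $Z$, a contradiction.
\end{proof}

\end{document}
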